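\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}

\title{The bulk-edge correspondence for torsion invariants\\ of interacting topological insulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the periodic table of topological insulators in the charge-conserving classes A, AI and AII survives arbitrary short-range interactions, in every dimension. The torsion entries are detected by a $\Z_2$-valued index of interacting states, which we construct in all dimensions congruent to $2$ or $3$ modulo $4$ and which obeys a bulk-edge correspondence. In particular, no gapped path of interacting Hamiltonians preserving charge and time reversal joins the three-dimensional strong topological insulator to an atomic insulator, and no surface of this insulator is both time-reversal invariant and short-range entangled. Neither translation invariance nor weak coupling is assumed.
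\end{abstract}

\noindent Keywords: topological insulators, interacting fermions, torsion invariants, bulk-edge correspondence.\\
Mathematics subject classification: Primary 81V70, Secondary 82B10, 19K56.

\section{Introduction}

Bourne, Carey and Rennie~\cite{BCR} derived the bulk-edge correspondence for the quantum Hall effect by factorising a $K$-homology class. One of their aims was to reach the torsion invariants of topological insulators, which no Kubo formula detects. For non-interacting electrons this programme has been carried out~\cite{BKR}, and there are versions for strong disorder~\cite{BSS,St} and curved interfaces~\cite{DSZ}. The periodic table~\cite{Kit,RSFL} has also been shown to classify the strong non-interacting phases completely~\cite{CS}.

All of these results concern a one-particle Fermi projection. An interacting ground state has no such projection, and the difficulty is not a technical one: Fidkowski and Kitaev~\cite{FK} found non-trivial free phases that interactions make trivial. For the insulators proper, in classes A, AI and AII, field theory predicts that this never happens~\cite{QHZ,WQZ,MFM,FH}.

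Rigorous results are known in dimension one~\cite{BO}, and in dimension two for the Hall conductance~\cite{HM,BBDF,KS20} and for the $\Z_2$ invariant, the latter due to Bachmann, Bols and Rahnama~\cite{BBR}. In higher dimensions Kapustin and Sopenko~\cite{KS22} construct real-valued invariants of gapped states, but these cannot see torsion. To our knowledge the stability of the torsion entries was open in every dimension $d\geq3$. This includes the strong topological insulator of Fu, Kane and Mele~\cite{FKM}.

In this paper we prove the prediction in all dimensions, together with a bulk-edge correspondence for the torsion entries. The pairing with a Dirac operator has no evident many-body analogue, since an interacting state cannot in general be twisted by a vector bundle. It can, however, be twisted by a line bundle of small curvature. We prepare the state in a way that breaks time reversal, and compare this preparation with its time reverse in the presence of $\lfloor d/2\rfloor$ transverse flux quanta. The idea of comparing a path with its time reverse comes from the band theory of Qi, Hughes and Zhang~\cite{QHZ}.

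\subsection{Statement of the main result}

We place $m$ fermionic modes on each site $x\in\Z^d$, with number operator $Q_x$. In classes AI and AII, time reversal $T$ is the second quantisation of an antiunitary on $\C^m$ with square $+1$ or $-1$ respectively. An \emph{atomic} state is a product of pure one-site states of definite charge. We are always free to stack a state with an atomic one ($T$-invariant in classes AI and AII), so $m$ is arbitrary.

A \emph{local evolution} is an automorphism generated in unit time by $\sum_x\Phi_x(s)$. The terms $\Phi_x(s)$ are self-adjoint, conserve charge and are piecewise continuous in $s$. Uniformly in $x$ and $s$, they are bounded and lie within $O(r^{-\infty})$ of operators supported in the ball $B(x,r)$. In classes AI and AII the evolution is \emph{symmetric} if $T\Phi_xT^{-1}=-\Phi_x$, so that it commutes with $T$. In class A there is no further condition.

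Two states are \emph{in the same phase} if a symmetric local evolution relates them. This is the case for the endpoints of any differentiable path of symmetric short-range Hamiltonians with unique, uniformly gapped ground states~\cite{BMNS,MO,BTW}. A state is \emph{short-range entangled} if some local evolution, which conserves charge but need not be symmetric, relates it to an atomic state. Two states \emph{agree deep in a half-space} if, for some $c>0$, their restrictions to $B(x,t^c)$ differ in norm by $O(t^{-c})$ whenever $x$ lies in the half-space at distance $t$ from its boundary.

In the three classes the non-zero entries of the periodic table are as follows.
\begin{center}
\begin{tabular}{c|cccccccc}
$d \bmod 8$&0&1&2&3&4&5&6&7\\ \hline
A&$\Z$&&$\Z$&&$\Z$&&$\Z$&\\
AI&$\Z$&&&&$2\Z$&&$\Z_2$&$\Z_2$\\
AII&$2\Z$&&$\Z_2$&$\Z_2$&$\Z$&&&
\end{tabular}
\end{center}
Each element is represented by the ground state of a lattice Dirac model, recalled in Section~\ref{sec:free}.

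\begin{thm}\label{thm:A}
Let $d\equiv2$ or $3 \pmod 4$. There is a map $\Ind$ from the $T$-invariant short-range entangled states on $\Z^d$ to $\Z_2$ with the following properties.
\begin{enumerate}
\item It is additive under stacking and vanishes on atomic states.
\item If two such states agree deep in some half-space, they have the same index.
\item It is constant on each phase.
\item The generator of each $\Z_2$ entry of the table is short-range entangled and has index $1$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:B}
In each of the classes A, AI and AII and in every dimension, distinct elements of the periodic table lie in distinct interacting phases.
\end{thm}

\begin{cor}\label{cor:C}
\begin{enumerate}
\item In dimension three, the index of a band insulator of class AII is its strong Fu--Kane--Mele invariant.
\item Let $H$ be a Hamiltonian with uniformly bounded, even, finite-range terms. Suppose that $H$ coincides with the generator of a $\Z_2$ entry on one side of a slab $|x_d|\leq w$, and with a gapped, symmetric, on-site quadratic Hamiltonian on the other. Then no ground state of $H$ is both $T$-invariant and short-range entangled.
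\end{enumerate}
\end{cor}

The interactions inside the slab are arbitrary. Section~\ref{sec:gauge} couples many-body states to weak magnetic fields. Section~\ref{sec:index} constructs the index and proves the results above. The one-particle computations are collected in an Appendix.

\section{Many-body states in weak magnetic fields}\label{sec:gauge}

\subsection{The setup and the locality estimates}

Let $L$ be a large integer. We work on the Fock space of a box $\Lambda\subset\Z^d$ of side $O(L)$, enlarged when convenient. All objects depend on $L$. Assertions are meant for large $L$, uniformly in sites, fields and time parameters. We write $f\prec g$ if $|f|=O(L^\varepsilon g)$ for every $\varepsilon>0$. A quantity is \emph{negligible} if it is $O(L^{-k})$ for every $k$, and $X\approx Y$ means that $\|X-Y\|$ is negligible. \emph{Near} means within distance $L^{o(1)}$. This way of discarding tails follows~\cite{BBDF}.

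A \emph{field} $A$ is an $\R/2\pi\Z$-valued $1$-cochain on the links $e$ of $\Lambda$, with plaquette flux $dA$. We put $\partial_e=\partial/\partial A_e$ and $\Delta_af(A)=f(A+a)-f(A)$. For a function $\chi$ on $\Lambda$ let $g_\chi=\exp(i\sum_x\chi_xQ_x)$.

\begin{defn}\label{def:local}
A family of operators $O_x(A)$, smooth in $A$, is \emph{local} if
\begin{enumerate}
\item $O_x(A+d\chi)=g_\chi O_x(A)g_\chi^*$;
\item its partial derivatives in $A$ of each fixed order $k\geq0$ have norm $\prec1$;
\item for some $r=L^{o(1)}$, it differs negligibly from an operator that is supported in $B(x,r)$ and depends only on the links in this ball.
\end{enumerate}
A \emph{local unitary} is the value $V(A)$ at $s=1$ of the solution of $i\partial_sV_s=\sum_x\Phi_x(s,A)V_s$, $V_0=1$, where the $\Phi_x$ are self-adjoint and local.
\end{defn}

Local operators conserve charge, so they are even, and local unitaries form a group. The approximant in (3) may be taken to satisfy (1) and (2): take the conditional expectation onto the ball and average over the remaining links. By the Landau--Kolmogorov inequality, a negligible function whose derivatives of each order are polynomially bounded in $L$ has negligible derivatives. So (3) passes to derivatives.

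We say that $A$ is \emph{weak at $x$} if $|dA|\leq CL^{-2}$ on $B(x,\rho L)$. Here $C,\rho>0$ are arbitrary fixed numbers, on which implied constants may depend. Near $x$, such a field is gauge equivalent to a real field $\tilde A\prec L^{-2}$ depending linearly on $dA$, namely its axial gauge centred at $x$.

\begin{lemma}\label{lem:local}
Let $V$ be a local unitary.
\begin{enumerate}
\item If $O$ is even and supported in a set $S$, then $V^*OV$ is supported near $S$, up to a negligible multiple of $\|O\|$. If $O_x$ is local, so is $V^*O_xV$. The family $V^*\partial_eV$, attached to an endpoint of $e$, is local.
\item Up to a negligible error, $V(A+u)V(A)^*$ is supported near the support of $u$, and depends only on the values of $A$ near that support.
\item If $f_x$ is a scalar local family and $A,a_1,\dots,a_k$ are weak at $x$, then $\Delta_{a_1}\cdots\Delta_{a_k}f_x(A)\prec L^{-2k}$.
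\end{enumerate}
\end{lemma}
\begin{proof}
By Duhamel's formula we may replace each $\Phi_x$ by its approximant, of range $r$ and norm at most $M$, where $r,M=L^{o(1)}$. By the Lieb--Robinson bound for even interactions~\cite{NSY}, deleting the terms at distance greater than $\ell\geq4r$ from $S$ changes $V^*OV$ by at most
$$\|O\|\,|S|\sum_{k\geq\ell/4r}(CMr^d)^k/k!.$$
This is negligible for a suitable $\ell=L^{o(1)}$. When $S$ has diameter $L^{o(1)}$, only $L^{o(1)}$ terms remain, so the derivatives of the truncated evolution are $\prec1$. Together with $V^*\partial_eV=-i\int_0^1V_s^*(\sum_x\partial_e\Phi_x)V_s\,ds$, this proves (1).

The unitary $V_s(A)^*V_s(A+u)$ is generated by $V_s(A)^*(\sum_x\Delta_u\Phi_x)V_s(A)$, in which only sites near the support of $u$ contribute. Conjugating by $V(A)$ gives (2).

For (3), pass to the axial gauge and write the difference as an integral of the $k$th derivative of $f_x$ in the directions $\tilde a_1,\dots,\tilde a_k$. Only $L^{o(1)}$ links contribute.
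\end{proof}

\subsection{Gauged states}

A \emph{gauged state} is a pair $\Psi=(V,\psi)$ of a local unitary and an atomic vector. We write $\Psi(A)=V(A)\psi$, and $C\Psi=(CV,\psi)$ for a local unitary $C$. Let $n_x$ be the projection onto the complement of the factor of $\psi$ at $x$. The operators $n_x$ commute, and their common kernel is $\C\psi$. Primes refer to a second gauged state $\Psi'=(V',\psi')$.

Time reversal acts by $O^T(A)=TO(-A)T^{-1}$ and $\Psi^T=(V^T,T\psi)$. It preserves locality. Since $T^2$ is a function of the total charge, $(O^T)^T=O$, and $(\Psi^T)^T=\Psi$ up to an irrelevant phase of $\psi$.

Let $U\subset\R^d$ be bounded and open, with $LU\cap\Z^d\subset\Lambda$. Call $(x,A)$ \emph{admissible} if $B(x,\rho L)\subset LU$ and $A$ is weak at $x$. For a negative power $\delta$ of $L$, we write $\Psi\sim_\delta\Psi'$ on $U$ if
$$\|n'_xV'(A)^*\Psi(A)\|\prec\delta\quad\text{for admissible }(x,A).$$
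We write $\Psi\sim\Psi'$ when $\delta=L^{-2d}$. A gauged state is \emph{symmetric} if $\Psi^T\sim\Psi$.

\begin{lemma}\label{lem:close}
Let $\Psi\sim_\delta\Psi'$, and let $O$ be even and supported in a set $S$ of sites admissible for $A$. Then the values of $\|O\,\cdot\|$ at $\Psi(A)$ and at $\Psi'(A)$ differ by $\prec|S|^{1/2}\delta\|O\|$, and so do the expectations of $O$. Consequently $\sim_\delta$ is an equivalence relation, preserved by local unitaries and by time reversal.
\end{lemma}
\begin{proof}
Up to a negligible error, $V'^*OV'$ is supported in a set $S'$ with $|S'|\prec|S|$. The projection $P=\prod_{x\in S'}(1-n'_x)$ changes $V'^*\Psi(A)$ by $\prec|S|^{1/2}\delta$. On the range of $P$, operators supported in $S'$ have the same expectations as in $\psi'$. This gives the estimates. The last sentence follows by applying them to conjugates of the projections $n_x$.
\end{proof}

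We say that $\Psi$ \emph{represents} an infinite-volume state $\omega$ on $U$ if, for some $c>0$, the restrictions of $\Psi(0)$ and $\omega$ to $B(x,L^c)$ differ by $O(L^{-c})$ whenever $B(x,\rho L)\subset LU$.

\begin{lemma}\label{lem:rep}
Every short-range entangled state is represented on $U$ by a gauged state. If $\Psi$ and $\Psi'$ represent the same state on $U$, then $\Psi\sim_\delta\Psi'$ on $U$ for some $\delta$.
\end{lemma}
\begin{proof}
Truncate each term of the preparing evolution to a ball of radius $L^{o(1)}$, chosen so that the error is negligible, and keep the terms supported in $\Lambda$. Let $\chi^x_y(A)$ be the sum of $A$ along a fixed shortest lattice path from $x$ to $y$. Put
$$\Phi_x(s,A)=g_{\chi^x(A)}\,\Phi_x(s)\,g_{\chi^x(A)}^*.$$
This family is gauge covariant because $\Phi_x(s)$ conserves charge, and it is then clearly local. The resulting gauged state represents $\omega$ by the Lieb--Robinson bound.

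For the second claim, $m_x=V^*V'n'_xV'^*V$ is local and $\|m_x(0)\psi\|^2=O(L^{-c})$. The number $\|m_x(A)\psi\|$ is gauge invariant, and in the axial gauge $\|m_x(A)-m_x(0)\|\prec L^{-2}$.
\end{proof}

\subsection{Improving the agreement of two states}

The agreement in Lemma~\ref{lem:rep} is too weak to be summed over the volume. We improve it by a Newton iteration, of the kind used for gap stability in~\cite{BHM}.

Call $S=\sum_xS_x$ \emph{$\delta$-small} if the $S_x$ are self-adjoint and local, with $\|S_x(A)\|\prec\delta$ for admissible $(x,A)$. Put $m'_x=V'n'_xV'^*$. Since $\|[[m'_x,S],S]\|\prec\delta^2$, for $\eta\geq\delta^2$ we have
\begin{equation}\label{eq:lin}
e^{iS}\Psi\sim_\eta\Psi'\iff\big\|(m'_x+i[m'_x,S])\Psi(A)\big\|\prec\eta\ \text{ for admissible }(x,A).
\end{equation}
In particular, an average of solutions $S$ is again a solution. In the same way, $e^{iS}e^{iS'}\Psi\sim_{\delta^2}e^{i(S+S')}\Psi$ for $\delta$-small $S$ and $S'$.

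\begin{lemma}\label{lem:newton}
If $\Psi\sim_\delta\Psi'$, there is a $\delta$-small $S$ with $e^{iS}\Psi\sim_{\delta^2}\Psi'$.
\end{lemma}
\begin{proof}
After conjugating by $V$ we may assume that $\Psi(A)=\psi$. We drop $A$ from the notation and write $m_x$ for $m'_x$. These are commuting projections annihilating $\Psi'$. The operator $M=\sum_xm_x$ has integer spectrum and kernel $\C\Psi'$. Let $M^{-1}$ be its inverse off the kernel, extended by zero.

Let $P_x$ be the projection onto $\psi$ in a ball of radius $L^{o(1)}$ that supports $m_x$ up to a negligible error. The family $v_x=m_xP_x$ is local and satisfies
$$v_x\psi=m_x\psi,\qquad v_x^*\Psi'=0,\qquad \|v_x\|\prec\delta\ \text{ at admissible points}.$$
Define the local family
$$R_x=\frac{1}{2\pi}\int_0^{2\pi}i(t-\pi)\,e^{itM}v_xe^{-itM}\,dt.$$
Then $R_x\Psi'=M^{-1}v_x\Psi'$ and $R_x^*\Psi'=0$. Put $S_x=i(R_x-R_x^*)$. By \eqref{eq:lin} we must show that $\|Y_x\psi\|\prec\delta^2$, where
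$$Y_x=v_x-\sum_y[m_x,R_y-R_y^*].$$
This operator is local and has norm $\prec\delta$. By Lemma~\ref{lem:close} it is enough to bound
\begin{equation}\label{eq:Y}
Y_x\Psi'=v_x\Psi'-M^{-1}\sum_ym_xv_y\Psi'.
\end{equation}

Consider $K_{xy}=[m_x,v_y]-[m_y,v_x]$. It is negligible unless $y$ is near $x$, and then it has norm $\prec\delta$. As $m_x$ and $m_y$ commute, $K_{xy}\psi=[v_x,v_y]\psi$, which has norm $\prec\delta^2$. By Lemma~\ref{lem:close} the same bound holds for $K_{xy}\Psi'=m_xv_y\Psi'-m_yv_x\Psi'$. So the sum in \eqref{eq:Y} equals $Mv_x\Psi'$ up to an error $\prec\delta^2$. Finally $v_x\Psi'$ is orthogonal to $\Psi'$, so $M^{-1}Mv_x\Psi'=v_x\Psi'$.
\end{proof}

\begin{prop}\label{prop:sym}
All relations below are on $U$.
\begin{enumerate}
\item If $\Psi^T\sim_\delta\Psi$, there is a symmetric gauged state $\tilde\Psi\sim_\delta\Psi$.
\item If $\Psi,\Psi'$ are symmetric and $\Psi\sim_\delta\Psi'$, there is a local unitary $C=C^T$ with $C\Psi\sim\Psi'$.
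\item Let $Q^+$ be the total charge of a fixed subset of the $m$ modes. Suppose that $\Psi\sim_\delta\Psi'$, and that $e^{itQ^+}\Psi\sim\Psi$ and $e^{itQ^+}\Psi'\sim\Psi'$ uniformly in $t$. Then there is a local unitary $C$ commuting with $Q^+$ such that $C\Psi\sim\Psi'$.
\end{enumerate}
\end{prop}
\begin{proof}
In each case it suffices to replace $\delta$ by $\eta=\max(\delta^2,L^{-2d})$, and then to repeat this step finitely often.

For (1), choose $S$ with $e^{iS}\Psi\sim_\eta\Psi^T$. Time reversal gives $e^{-iS^T}\Psi^T\sim_\eta\Psi$, and hence $e^{i(S-S^T)}\Psi\sim_\eta\Psi$. Averaging with the solution $0$ gives $e^{i(S-S^T)/2}\Psi\sim_\eta\Psi$. Therefore
$$(e^{iS/2}\Psi)^T\sim_\eta e^{-iS^T/2}e^{iS}\Psi\sim_\eta e^{iS/2}e^{i(S-S^T)/2}\Psi\sim_\eta e^{iS/2}\Psi.$$

For (2), if $S$ solves \eqref{eq:lin} then so does $-S^T$. Their average $\bar S$ is a solution with $(e^{i\bar S})^T=e^{i\bar S}$. For (3), average $e^{itQ^+}Se^{-itQ^+}$ over $t\in[0,2\pi]$.
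\end{proof}

\subsection{The relative phase of two preparations}

Let $\Psi\sim\Psi'$ on $U$, and let $R\subset U$ be open. We consider fields $A$ and $a$ whose plaquette fluxes are $O(L^{-2})$ on $LR$. We require $a$ to be supported in $LK$ for some compact $K\subset R$. Nothing is required of $A$ outside $LR$. Put
$$\lambda=V^*V',\qquad Y(A;a)=\lambda(A+a)\lambda(A)^*,\qquad z_{\Psi,\Psi'}(A;a)=\langle\psi,Y(A;a)\psi\rangle.$$
The unitaries $X=V(A+a)V(A)^*$ and $X'=V'(A+a)V'(A)^*$ are two ways of switching on the field $a$, and
\begin{equation}\label{eq:X}
z_{\Psi,\Psi'}(A;a)=\langle\Psi(A),X^*X'\Psi(A)\rangle.
\end{equation}
By Lemma~\ref{lem:local}, $J_e(A)=-i\langle\psi,(\partial_e\lambda)\lambda^*\psi\rangle$ is a real, gauge-invariant, local function.

\begin{prop}\label{prop:z}
\begin{enumerate}
\item $\|Y\psi-z\psi\|\prec L^{-3d/2}$. In particular $|z|=1+o(1)$.
\item Up to $o(1)$, we have $z_{\Psi,\Psi'}z_{\Psi',\Psi''}=z_{\Psi,\Psi''}$ and $z(A;a)z(A+a;a')=z(A;a+a')$.
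\item The number $z(A;a)$ is invariant under gauge transformations of $A$. Up to a negligible error it depends only on the values of $A$ near $LK$. If $u,u'$ have flux $O(L^{-2})$ on $LR$ and supports at distance at least $\rho L$, then
$$z(A+u+u';a)\,z(A;a)=z(A+u;a)\,z(A+u';a)+o(1).$$
\item We have $z_{C\Psi,C\Psi'}=z_{\Psi,\Psi'}$ and $z_{\Psi^T,\Psi'^T}(A;a)=\overline{z_{\Psi,\Psi'}(-A;-a)}$.
\item Suppose that $\lambda(A)$ and $\lambda(A+a)$ depend smoothly on a parameter, with derivatives of norm $\prec L^d$, and that the hypotheses hold uniformly. Then $\dot z/z=\Delta_a\langle\psi,\dot\lambda\lambda^*\psi\rangle+o(1)$. In particular, if only $A$ varies and $\dot A_e=O(L^{-1})$, then
\begin{equation}\label{eq:der}
\dot z/z=i\sum_e\Delta_aJ_e(A)\,\dot A_e+o(1).
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
(1) The unitary $Y$ is supported near $LK$, so $n_xY\psi\approx0$ for all $x$ not near $LK$. Near $LK$, the unitary $\lambda(A)^*$ carries $\psi$ to $\psi'$ and $\lambda(A+a)$ carries $\psi'$ back to $\psi$, in the sense of Lemma~\ref{lem:close}. So $\|n_xY\psi\|\prec L^{-2d}$ for every $x$. Now use $1-|\psi\rangle\langle\psi|\leq\sum_xn_x$.

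(2) By (1), $X'^*X''-z_{\Psi',\Psi''}$ is $o(1)$ on $\Psi'(A)$. This operator is supported near $LK$, so by Lemma~\ref{lem:close} it is also $o(1)$ on $\Psi(A)$. The first identity now follows from \eqref{eq:X}. The second follows from (1) and $Y(A;a+a')=Y(A+a;a')Y(A;a)$.

(3) The first two claims hold because $\psi$ is an eigenvector of $g_\chi$, and by Lemma~\ref{lem:local}(2). For fixed $a$, the map $A\mapsto Y(A)=Y(A;a)$ is itself a local unitary. So Lemma~\ref{lem:local}(2) gives $Y(A+u+u')Y(A+u)^*\approx Y(A+u')Y(A)^*$. Apply both sides to $\psi$ and use (1).

(4) is immediate from the definition.

(5) Let $G_1$ and $G_0$ be the values of $\dot\lambda\lambda^*$ at $A+a$ and at $A$. Then $\dot Y=G_1Y-YG_0$. Take the expectation in $\psi$ and apply (1) to $Y$ and $Y^*$. The error is $\prec L^{d-3d/2}$.
\end{proof}

\section{The bulk-edge correspondence and the index}\label{sec:index}

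\subsection{Overview of the construction}

Write $d=2n$ or $d=2n+1$, with $n\geq1$. The torus $\T^{d-2}$ embeds in $\R^{d-1}$ with trivial normal bundle. We may therefore fix a smoothly embedded closed tube in $\R^d$ with interior
$$R\cong\mathbb{D}^2\times(\T^2)^{n-1}\quad(d=2n),\qquad R\cong\mathbb{D}^2\times(\T^2)^{n-1}\times S^1\quad(d=2n+1).$$
By translating and dilating it we can place it in any open set.

On each of the $n$ two-dimensional factors choose a line bundle with connection, trivialised with its connection outside a small disc, and of total curvature $2\pi$. Pull these back to $R$, and call their curvatures $F_1,\dots,F_n$. Choose a frame at each point of $R\cap L^{-1}\Z^d$, equal to the given trivialisation outside the disc. Parallel transport along links then defines fields $a_1,\dots,a_n$, which we set to zero on links not contained in $LR$. Their plaquette fluxes in $LR$ are $L^{-2}F_j(x/L)+O(L^{-3})$. The field $a_1$ is supported in $LK$ with $K\subset R$ compact.

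For odd $d$, let $\vartheta$ be a closed $1$-form of period one pulled back from $S^1$. We discretise it by integrating along links, so that $\vartheta_e=O(L^{-1})$. For even $d$ we put $\vartheta=0$.

Let $\Psi\sim\Psi'$ on a ball $U$ containing the closed tube. With $\Delta^\times_uf(A)=f(A+u)/f(A)$, define
$$D_\varphi(\Psi,\Psi')=\big(\Delta^\times_{a_2}\cdots\Delta^\times_{a_n}z_{\Psi,\Psi'}(\,\cdot\,;a_1)\big)(\varphi\vartheta).$$
For even $d$ this is a single number $D(\Psi,\Psi')$, within $o(1)$ of the unit circle. For odd $d$, the field $2\pi\vartheta$ is a pure gauge on $LR$. So $\varphi\mapsto D_\varphi$ is $2\pi$-periodic up to a negligible error, and has a winding number $N(\Psi,\Psi')\in\Z$.

For a symmetric $\Psi$, the index will be read from the sign of $D(\Psi,\Psi^T)$ or the parity of $N(\Psi,\Psi^T)$. Time reversal reverses all the fluxes, so we first need to know how $D$ and $N$ depend on their signs.

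\subsection{The details}

\begin{lemma}\label{lem:odd}
Replacing one field $a_j$ by $-a_j$ inverts $D$ up to $o(1)$ if $d$ is even, and changes the sign of $N$ if $d$ is odd. The same holds when some of the other fields have already been reversed.
\end{lemma}
\begin{proof}
The signs of the other fields play no role in the argument. Put
$$E_\varphi(u)=\big(\Delta^\times_u\Delta^\times_{a_2}\cdots\Delta^\times_{a_n}z(\,\cdot\,;a_1)\big)(\varphi\vartheta).$$
The product of the two values of $D_\varphi$, for $a_j$ and for $-a_j$, is $E_\varphi(-a_j)^{-1}+o(1)$. For $j\geq2$ this is an algebraic identity. For $j=1$ it follows from $z(A;-a_1)z(A-a_1;a_1)=1+o(1)$. In the sums below only the $O(L^d)$ links near $LK$ contribute, because of the difference $\Delta_{a_1}$.

Let $d=2n+1$ and $u=-a_j$. By \eqref{eq:der},
$$\partial_\varphi\log E_\varphi(u)=i\sum_e\Delta_u\Delta_{a_1}\cdots\Delta_{a_n}J_e(\varphi\vartheta)\,\vartheta_e+o(1).$$
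By Lemma~\ref{lem:local}(3) the sum is $\prec L^{d-2(n+1)-1}=L^{-2}$. So $E_\varphi(u)$ has winding number zero.

Let $d=2n$. Let $u$ be the discretisation of a connection on the closed tube, and $\eta$ that of a smooth $1$-form. Then
$$\partial_t\log E(u+t\eta)=i\sum_e\Delta_{a_1}\cdots\Delta_{a_n}J_e(u+t\eta)\,\eta_e+o(1),$$
and the sum is $\prec L^{d-2n-1}=L^{-1}$. Together with gauge invariance, this shows that up to $o(1)$ the number $E(u)$ depends only on the isomorphism class of the line bundle underlying $u$.

For $j=1$ the bundle underlying $-a_1$ is trivial on the tube, and $E(0)=1$. For $j\geq2$ we replace $-a_j$ by a field $u$ of the same class, supported over a disc in $\T^2$ disjoint from that of $a_j$. Then $\Delta^\times_u\Delta^\times_{a_j}z=1+o(1)$ by Proposition~\ref{prop:z}(3). In both cases $E(-a_j)=1+o(1)$.
\end{proof}

Now let $d\equiv2$ or $3\pmod4$, so that \emph{$n$ is odd}. By Proposition~\ref{prop:z}(4), time reversal conjugates $D_\varphi$ and reverses $\varphi$ and all the $a_j$. Lemma~\ref{lem:odd} gives
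\begin{equation}\label{eq:T}
D(\Psi^T,\Psi'^T)=D(\Psi,\Psi')+o(1)\quad(d\text{ even}),\qquad N(\Psi^T,\Psi'^T)=-N(\Psi,\Psi')\quad(d\text{ odd}).
\end{equation}
Let $\Psi$ be symmetric. For even $d$, \eqref{eq:T} and Proposition~\ref{prop:z}(2) give
$$D(\Psi,\Psi^T)^2=D(\Psi,\Psi^T)D(\Psi^T,\Psi)+o(1)=1+o(1).$$
We can therefore define $I(\Psi)\in\{\pm1\}$ by
$$D(\Psi,\Psi^T)=I(\Psi)+o(1)\quad(d\text{ even}),\qquad I(\Psi)=(-1)^{N(\Psi,\Psi^T)}\quad(d\text{ odd}).$$

\begin{prop}\label{prop:I}
Let $\Psi$ and $\Psi'$ be symmetric on a ball $U$.
\begin{enumerate}
\item If $\Psi\sim_\delta\Psi'$ on $U$ for some $\delta$, then $I(\Psi)=I(\Psi')$.
\item The sign $I(\Psi)$ does not depend on the frames, nor on the position and size of the tube in $U$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) If $C=C^T$, then $I(C\Psi)=I(\Psi)$ by Proposition~\ref{prop:z}(4). So by Proposition~\ref{prop:sym}(2) we may assume that $\Psi\sim\Psi'$. For even $d$ we have, up to $o(1)$,
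$$D(\Psi',\Psi'^T)=D(\Psi',\Psi)\,D(\Psi,\Psi^T)\,D(\Psi^T,\Psi'^T),$$
and the outer factors cancel by \eqref{eq:T}. For odd $d$ the same computation gives
$$N(\Psi',\Psi'^T)=N(\Psi,\Psi^T)+2N(\Psi',\Psi).$$

(2) Join two choices by a continuous path of tubes and frames, which is possible because $U$ is convex and $U(1)$ is connected. All estimates are uniform along the path. The link variables vary continuously, except at the boundary of the tube, where they affect $z$ negligibly. So neither a number within $o(1)$ of $\{\pm1\}$ nor a winding number can jump.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}, parts (1)--(3)]
Let $\omega$ be $T$-invariant and short-range entangled, and let $U$ be a ball. By Lemma~\ref{lem:rep}, some $\Psi$ represents $\omega$ on $U$. So does $\Psi^T$, and hence $\Psi^T\sim_\delta\Psi$. By Proposition~\ref{prop:sym}(1) and Lemma~\ref{lem:close} we may take $\Psi$ to be symmetric.

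For large $L$, the sign $I(\Psi)$ does not depend on $\Psi$ or on the tube, by Lemma~\ref{lem:rep} and Proposition~\ref{prop:I}. It does not depend on $U$, as any two balls lie in a third. The choices made at scale $L+1$ are also allowed at scale $L$, with the tube dilated by $(L+1)/L$. So the sign is eventually constant in $L$. We define $\Ind(\omega)$ by
$$(-1)^{\Ind(\omega)}=I(\Psi)\quad\text{for large }L.$$

The function $z$ is multiplicative under stacking and equals $1$ when $V=V'=1$. This proves (1). If $\omega$ and $\omega'$ agree deep in a half-space, choose $U$ so that $LU$ lies in that half-space at distance of order $L$ from its boundary. One symmetric gauged state then represents both states on $U$, which proves (2).

For (3), let $\omega'=\omega\circ\beta$ with $\beta$ a symmetric local evolution. Let $\beta_+$ be generated by those terms of $\beta$ with $x_d>0$. The state $\omega\circ\beta_+$ is $T$-invariant and short-range entangled. By the Lieb--Robinson bound it agrees with $\omega'$ deep in the upper half-space and with $\omega$ deep in the lower one. Now apply (2) twice.
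\end{proof}

\subsection{Pairings with $K$-theory and the periodic table}\label{sec:free}

Let $q=2$ for even $d$ and $q=1$ for odd $d$. Let $\Gamma_0,\dots,\Gamma_{d+q}$ be anticommuting self-adjoint unitaries acting irreducibly on $\C^m$. For $y=(y_0,\dots,y_q)\in S^q$ consider the nearest-neighbour Bloch Hamiltonian
$$h(k;y)=\frac{1-y_0}{2}\sum_{j=1}^d\big(\sin k_j\,\Gamma_j+(1-\cos k_j)\Gamma_0\big)+y_0\Gamma_0+\sum_{i=1}^qy_i\Gamma_{d+i}.$$
It is invertible for all $k$ and $y$. At the north pole $y_0=1$ it is the atomic Hamiltonian $\Gamma_0$. We call its value at the south pole $y_0=-1$ the \emph{Dirac model}. The following facts are standard~\cite{QHZ,RSFL}.

\begin{enumerate}
\item If $d\equiv2,3\pmod4$, there is an antiunitary $T$ commuting with $\Gamma_0$ and anticommuting with the other $\Gamma_j$. Its square is $-1$ for $d\equiv2,3\pmod 8$ and $+1$ for $d\equiv6,7\pmod8$. It maps $h(k;y)$ to $h(-k;y_0,-y_1,\dots,-y_q)$. The Dirac model generates the $\Z_2$ entry of the table.
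\item For even $d$, the Dirac model commutes with $\sigma=i\Gamma_{d+1}\Gamma_{d+2}$. It splits into blocks $h^\pm$ with $\sigma=\pm1$, which have opposite top Chern numbers of modulus one. Up to an on-site unitary, they are exchanged by the reflection $x_1\mapsto-x_1$. The elements of the integer entries of the table are represented by copies of $h^+$ or of $h^-$.
\item For odd $d$, the family over $\T^d\times S^1$ has top Chern number $\pm1$.
\end{enumerate}
The Chern numbers are degrees of $h/|h|$, and the value $-\Gamma_0$ has a single regular preimage, at $k=0$ and $y_0=-1$.

Transporting the Fermi projection from the north to the south pole, along the meridian through $y_1=1$, defines a local evolution. So the ground state of the Dirac model is short-range entangled. In the Appendix we couple this evolution to fields and prove the following. For even $d$, let $Q^\pm$ be the total charges of the modes with $\sigma=\pm1$, and put $\Sigma=(Q^+-Q^-)/2$.

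\begin{lemma}\label{lem:free}
On any ball, the ground state of the Dirac model is represented by a gauged state $\Omega=(\alpha,\psi)$ with the following properties.
\begin{enumerate}
\item For even $d$, we have $e^{itQ^\pm}\Omega\sim\Omega$ uniformly in $t$. For a sign $\epsilon$,
$$\Delta_{a_1}\cdots\Delta_{a_n}\langle\Omega(A),Q^\pm\Omega(A)\rangle\big|_{A=0}=\pm\epsilon+o(1).$$
\item For $d\equiv2\pmod4$, the gauged state $\Omega$ is symmetric and $\alpha^T=e^{i\pi\Sigma}\alpha e^{-i\pi\Sigma}$.
\item For $d\equiv3\pmod4$, the gauged state $\Omega$ is symmetric and $N(\Omega,\Omega^T)=\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:A}, part (4)]
For odd $d$ this is Lemma~\ref{lem:free}(3). For even $d$, apply Proposition~\ref{prop:z}(5) to the pair $\Omega$, $e^{it\Sigma}\Omega$. Here $\lambda=\alpha^*e^{it\Sigma}\alpha$ and $\dot\lambda\lambda^*=i\alpha^*\Sigma\alpha$, so
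$$z_{\Omega,e^{it\Sigma}\Omega}(A;a_1)=\exp\big(it\,\Delta_{a_1}\langle\Omega(A),\Sigma\,\Omega(A)\rangle\big)+o(1).$$
At $t=\pi$ the left side is $z_{\Omega,\Omega^T}(A;a_1)$, by \eqref{eq:X} and Lemma~\ref{lem:free}(2). Lemma~\ref{lem:free}(1) now gives $D(\Omega,\Omega^T)=e^{i\pi\epsilon}+o(1)=-1+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The $\Z_2$ entries are covered by Theorem~\ref{thm:A}. For the integer entries we may forget time reversal. Let $\omega_k$ be the ground state of $|k|$ copies of $h^{\mathrm{sgn}\,k}$. The state $\omega_1\otimes\omega_{-1}$ is short-range entangled. So if $\omega_k$ and $\omega_l$ are in the same phase, stacking with $\omega_{-l}$ shows that $\omega_{k-l}$ is short-range entangled.

Suppose then that $\omega_k$ is short-range entangled for some $k\neq0$. By reflection so is $\omega_{-k}$, and we may take $k>0$. Gauging the two preparations separately gives a gauged state $\Psi=(V,\psi)$ representing $\omega_k\otimes\omega_{-k}$. The unitary $V$ commutes with the charge $Q^+$ of the first factor, including its atomic ancillas, and $\psi$ is an eigenvector of $Q^+$.

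The same state is represented by the gauged state $\Omega_k$ consisting of $k$ copies of $\Omega$ and the ancillas. By Lemma~\ref{lem:rep} and Proposition~\ref{prop:sym}(3), we have $C\Psi\sim\Omega_k$ for some $C$ commuting with $Q^+$. The expectation of $Q^+$ in $C\Psi(A)$ does not depend on $A$. In both gauged states, adding $a_1$ changes the one-site charges only near $LK$, and there the two states agree to order $L^{-2d+o(1)}$. Hence
$$\Delta_{a_1}\langle\Omega_k(A),Q^+\Omega_k(A)\rangle=o(1)$$
for every $A$ that is a sum of some of $a_2,\dots,a_n$. Lemma~\ref{lem:free}(1) gives $k=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
(1) After adding atomic bands, a three-dimensional band insulator of class AII is homotopic to a sum of atomic bands, stacks of the two-dimensional generator, and $\nu_0$ copies of the Dirac model, where $\nu_0$ is its strong invariant~\cite{FKM,Kit}. Adjacent layers of a stack cancel in pairs along a symmetric gapped path. So the index is $\nu_0$ by Theorem~\ref{thm:A}.

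(2) Let $\omega$ be a ground state, and let $H_0$ be the gapped quadratic Hamiltonian on one side. The quasi-particle annihilators of $H_0$ attached to a site $x$ have the form
$$b=\int f(t)\,\tau^{H_0}_t(c)\,dt.$$
Here $c$ is a creation or annihilation operator at $x$, $\tau$ denotes time evolution, and the Schwartz function $f$ selects only strictly negative energy transfers. The same integral formed with $H$ annihilates every ground state of $H$. By the Lieb--Robinson bound the two integrals differ by $O(|x_d|^{-\infty})$ on that side, so $\omega(b^*b)=O(|x_d|^{-\infty})$.

The ground state of $H_0$ is prepared from an atomic state by a quadratic local evolution. This evolution carries the one-site annihilators of the atomic state to rapidly convergent sums of the operators $b$. The argument of Lemma~\ref{lem:close} then shows that $\omega$ agrees with the ground state of $H_0$ deep in the half-space. If $\omega$ were $T$-invariant and short-range entangled, Theorem~\ref{thm:A} would give it index $1$ from one side and index $0$ from the other.
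\end{proof}

\begin{remark}
The symmetry hypothesis in Corollary~\ref{cor:C}(2) is essential to the obstruction: restricting the preparation of the Dirac model to a half-space gives a short-range entangled surface that breaks $T$. Short-range entanglement is not expected to be replaceable by a spectral gap, since symmetric gapped surfaces with anyonic excitations are predicted~\cite{CFV}. We do not claim that the periodic table exhausts the interacting phases. Our method needs a conserved charge, so it says nothing about superconductors without one.
\end{remark}

\appendix
\section*{Appendix: Computing the one-particle response}

We prove Lemma~\ref{lem:free}.

\subsubsection*{The gauged preparation}

Let $h_A(y)$ be the restriction of $h(y)$ to $\Lambda$, with each hopping term multiplied by the phase of its link. Choose a smooth function $f$ that equals $1$ and $0$ on neighbourhoods of the negative and positive spectra of all the $h(y)$. Put $P=P_A(y)=f(h_A(y))$. By the Fourier representation of $f$ and finite propagation speed, the kernels of $P$ and of its derivatives in $A$ and $y$ decay faster than any power. So does their dependence on distant links.

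Along the meridian $y(s)$ through $y_1=1$, solve Kato's equation
$$\partial_su=[\partial_sP,P]\,u,\qquad u(0)=1.$$
The second quantisation $\alpha$ of $u(1)$ is a local unitary. Let $\psi$ be the atomic vector filling the range of $P_0=(1-\Gamma_0)/2$, and put $\Omega=(\alpha,\psi)$.

Let $(x,A)$ be admissible. After a gauge transformation, $A$ coincides on $B(x,L^{1/2})$ with a field of size $O(L^{-3/2})$ on all of $\Z^d$. For that field the Hamiltonians remain gapped, $P$ is their Fermi projection, and $u(s)P_0u(s)^*=P(y(s))$. So these identities hold for the original operators near $x$, up to negligible errors.

Thus $\Omega(A)$ is a Slater determinant whose one-particle density near $x$ is the value of $P_A$ at the south pole, whichever meridian is used. The norm $\|n_x\alpha^*\Xi\|^2$ is bounded by the expectation in $\Xi$ of a quadratic operator, the number of excitations at $x$. Hence quasi-free gauged states whose one-particle densities agree in this way are related by $\sim$.

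The density at the south pole commutes with $\sigma$, which gives $e^{itQ^\pm}\Omega\sim\Omega$. The unitary $\alpha^T$ is the transport along the opposite meridian, so $\Omega^T\sim\Omega$. For even $d$, conjugation by $e^{it\sigma/2}$ rotates $(y_1,y_2)$ through the angle $t$. So this opposite transport is also $e^{i\pi\Sigma}\alpha e^{-i\pi\Sigma}$.

\subsubsection*{The generalised St\v{r}eda formula}

We use the following result of Elliott~\cite{El}; see also~\cite[Sections 5.6 and 5.7]{PSB}. Consider a gapped, translation-invariant, finite-range Hamiltonian on $\Z^d$, with Fermi projection $P_B$ in a small constant magnetic field $B$, regarded as a $2$-form. Let $\mathcal T$ be the trace per unit volume, and identify $d$-forms with numbers.

\begin{enumerate}
\item If $d=2n$, then $\mathcal T(P_B)$ is a polynomial in $B$ of degree at most $n$. Its part of degree $n$ is $\pm\mathrm{Ch}\,(B/2\pi)^n/n!$, where $\mathrm{Ch}$ is the top Chern number.
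\item If $d=2n+1$ and the Hamiltonian depends on $y\in S^1$, regarded as an extra momentum, put
$$c_j(B)=\oint\mathcal T\big(P_B[\partial_yP_B,[X_j,P_B]]\big)\,dy,$$
where the $X_j$ are the position operators. For a constant $1$-form $\xi$, the sum $\sum_j\xi_jc_j(B)$ is a polynomial in $B$ of degree at most $n$. Its part of degree $n$ is $\pm\mathrm{Ch}\;\xi\wedge(B/2\pi)^n/n!$, where $\mathrm{Ch}$ is the top Chern number of the family.
\end{enumerate}
The signs depend only on $d$ and on conventions.

To apply this, let $w_x$ be a scalar local family, and let $B_j$ be the constant field $L^{-2}F_j(x/L)$. Near $x$, the axial gauges of $a_j$ and $B_j$ differ by $\prec L^{-3}$. The integral formula in the proof of Lemma~\ref{lem:local}(3) therefore gives
\begin{equation}\label{eq:freeze}
\Delta_{a_1}\cdots\Delta_{a_n}w_x(\varphi\vartheta)-\Delta_{B_1}\cdots\Delta_{B_n}w_x(0)\prec L^{-2n-1}.\tag{A.1}
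\end{equation}
We also note that the $n$-fold difference of $B^n/n!$ is $B_1\wedge\dots\wedge B_n$, and that terms of lower degree do not contribute.

\subsubsection*{Even dimensions}

Let $w_x(A)$ be the expectation in $\Omega(A)$ of the part of $Q^\pm$ at $x$. In a constant field of size $O(L^{-2})$ it is, up to a negligible error, the value of $\mathcal T(P_B)$ for $h^\pm$. Only sites near $LK$ contribute to the difference $\Delta_{a_1}$. Summing \eqref{eq:freeze} over these sites gives a Riemann sum with an error $\prec L^{-1}$. Its limit is
$$\pm\,\mathrm{Ch}(h^\pm)\int_R\frac{F_1\wedge\dots\wedge F_n}{(2\pi)^n},$$
with the same leading sign for both blocks. The integral is $\pm1$, and the two Chern numbers are opposite. This proves part (1).

\subsubsection*{Odd dimensions}

Here $\lambda=\alpha^*\alpha^T$. Since $\Omega^T\sim\Omega$ with negligible error, at admissible points
$$iJ_e\approx\langle\psi,(\alpha^T)^*\partial_e\alpha^T\psi\rangle-\langle\psi,\alpha^*\partial_e\alpha\,\psi\rangle.$$
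By Duhamel's formula and the cyclicity of the trace,
$$\langle\psi,\alpha^*\partial_e\alpha\,\psi\rangle=\Tr(P_0u^*\partial_eu)\approx\int_0^1\Tr\big(P\,\partial_e[\partial_sP,P]\big)\,ds=\int_0^1\Tr\big(P[\partial_sP,\partial_eP]\big)\,ds.$$
The two meridians make up the circle, so $iJ_e\approx\pm\oint\Tr(P[\partial_yP,\partial_eP])\,dy$.

In a constant field this number is the same for all links $e$ in direction $j$, by magnetic translation covariance. The sum of $\partial_eP$ over those links is $\pm i[X_j,P]$. Hence $J_e\approx\pm c_j(B)$, with a sign independent of $j$. By \eqref{eq:der} and \eqref{eq:freeze},
\begin{align*}
N(\Omega,\Omega^T)&=\frac1{2\pi}\int_0^{2\pi}\sum_e\Delta_{a_1}\cdots\Delta_{a_n}J_e(\varphi\vartheta)\,\vartheta_e\,d\varphi+o(1)\\
&=\pm\,\mathrm{Ch}\int_R\frac{\vartheta\wedge F_1\wedge\dots\wedge F_n}{(2\pi)^n}+o(1)=\pm1+o(1).
\end{align*}
As $N$ is an integer, this proves part (3). \qed

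\begin{thebibliography}{99}
\small
\bibitem{BBDF} S. Bachmann, A. Bols, W. De Roeck and M. Fraas. A many-body index for quantum charge transport. \emph{Comm. Math. Phys.} 375 (2020), 1249--1272.
\bibitem{BBR} S. Bachmann, A. Bols and M. Rahnama. Many-body Fu--Kane--Mele index. arXiv:2406.19463.
\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims. Automorphic equivalence within gapped phases of quantum lattice systems. \emph{Comm. Math. Phys.} 309 (2012), 835--871.
\bibitem{BTW} L. Becker, S. Teufel and M. Wesle. Automorphic equivalence within gapped phases of infinitely extended fermion systems. Preprint, 2025.
\bibitem{BSS} A. Bols, J. Schenker and J. Shapiro. Fredholm homotopies for strongly-disordered 2D insulators. arXiv:2110.07068.
\bibitem{BCR} C. Bourne, A. L. Carey and A. Rennie. The bulk-edge correspondence for the quantum Hall effect in Kasparov theory. \emph{Lett. Math. Phys.} 105 (2015), 1253--1273.
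\bibitem{BKR} C. Bourne, J. Kellendonk and A. Rennie. The $K$-theoretic bulk-edge correspondence for topological insulators. \emph{Ann. Henri Poincar\'e} 18 (2017), 1833--1866.
\bibitem{BO} C. Bourne and Y. Ogata. The classification of symmetry protected topological phases of one-dimensional fermion systems. \emph{Forum Math. Sigma} 9 (2021), e25.
\bibitem{BHM} S. Bravyi, M. B. Hastings and S. Michalakis. Topological quantum order: stability under local perturbations. \emph{J. Math. Phys.} 51 (2010), 093512.
\bibitem{CFV} X. Chen, L. Fidkowski and A. Vishwanath. Symmetry enforced non-Abelian topological order at the surface of a topological insulator. \emph{Phys. Rev. B} 89 (2014), 165132.
\bibitem{CS} J.-H. Chung and J. Shapiro. Topological classification of insulators: III. Non-interacting spectrally-gapped systems in all dimensions. arXiv:2602.12512.
\bibitem{DSZ} A. Drouot, J. Shapiro and X. Zhu. Geometric bulk-edge correspondence for $\Z_2$-topological insulators. arXiv:2606.27318.
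\bibitem{El} G. A. Elliott. On the $K$-theory of the $C^*$-algebra generated by a projective representation of a torsion-free discrete abelian group. In \emph{Operator Algebras and Group Representations I}, Pitman, 1984, 157--184.
\bibitem{FK} L. Fidkowski and A. Kitaev. Effects of interactions on the topological classification of free fermion systems. \emph{Phys. Rev. B} 81 (2010), 134509.
\bibitem{FH} D. S. Freed and M. J. Hopkins. Reflection positivity and invertible topological phases. \emph{Geom. Topol.} 25 (2021), 1165--1330.
\bibitem{FKM} L. Fu, C. L. Kane and E. J. Mele. Topological insulators in three dimensions. \emph{Phys. Rev. Lett.} 98 (2007), 106803.
\bibitem{HM} M. B. Hastings and S. Michalakis. Quantization of Hall conductance for interacting electrons on a torus. \emph{Comm. Math. Phys.} 334 (2015), 433--471.
\bibitem{KS20} A. Kapustin and N. Sopenko. Hall conductance and the statistics of flux insertions in gapped interacting lattice systems. \emph{J. Math. Phys.} 61 (2020), 101901.
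\bibitem{KS22} A. Kapustin and N. Sopenko. Local Noether theorem for quantum lattice systems and topological invariants of gapped states. \emph{J. Math. Phys.} 63 (2022), 091903.
\bibitem{Kit} A. Kitaev. Periodic table for topological insulators and superconductors. \emph{AIP Conf. Proc.} 1134 (2009), 22--30.
\bibitem{MO} A. Moon and Y. Ogata. Automorphic equivalence within gapped phases in the bulk. \emph{J. Funct. Anal.} 278 (2020), 108422.
\bibitem{MFM} T. Morimoto, A. Furusaki and C. Mudry. Breakdown of the topological classification $\Z$ for gapped phases of noninteracting fermions by quartic interactions. \emph{Phys. Rev. B} 92 (2015), 125104.
\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young. Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems. \emph{Contemp. Math.} 717 (2018), 93--115.
\bibitem{PSB} E. Prodan and H. Schulz-Baldes. \emph{Bulk and Boundary Invariants for Complex Topological Insulators}. Springer, 2016.
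\bibitem{QHZ} X.-L. Qi, T. L. Hughes and S.-C. Zhang. Topological field theory of time-reversal invariant insulators. \emph{Phys. Rev. B} 78 (2008), 195424.
\bibitem{RSFL} S. Ryu, A. P. Schnyder, A. Furusaki and A. W. W. Ludwig. Topological insulators and superconductors: tenfold way and dimensional hierarchy. \emph{New J. Phys.} 12 (2010), 065010.
\bibitem{St} T. Stoiber. A spectral localizer approach to strong topological invariants in the mobility gap regime. arXiv:2410.22214.
\bibitem{WQZ} Z. Wang, X.-L. Qi and S.-C. Zhang. Topological order parameters for interacting topological insulators. \emph{Phys. Rev. Lett.} 105 (2010), 256803.
\end{thebibliography}

\end{document}
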